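\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\P{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\C{{\mathcal C}}
\def\F{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\wh}{\widehat}
\newcommand{\up}{\uparrow}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\II}{\operatorname{II}}

\begin{document}

\title{Conic connections on cone structures of complete intersection type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to local isomorphism, the cone structures that admit a
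characteristic conic connection and whose fibers are smooth complete
intersections of dimension at least two. The fibers may vary in moduli. We
show that the cubic torsion vanishes as soon as one of their equations is not
a quadric, and that it vanishes if and only if the structure is given by the
lines on a weighted complete intersection of an explicit form.

Non-zero cubic torsion occurs only for conformal structures and for one further
series, which depends on arbitrary functions and comes from Levi-Civita's
geodesically equivalent metrics. For intersections of three or more quadrics,
this last statement is proved when their dimension is at least twice their
codimension. As an application, a Fano manifold of Picard number one is a
weighted complete intersection if its general variety of minimal rational
tangents is a smooth non-degenerate complete intersection of dimension at
least two.
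\end{abstract}
\maketitle

\section{Introduction}
Prescribing a projective submanifold $\C_x\subset\P T_xM$ of directions at each
point of a complex manifold $M$ defines a cone structure, and prescribing a
curve in each of these directions defines a conic connection. The null cones
and null geodesics of a holomorphic conformal structure are the classical
example. In algebraic geometry, the minimal rational curves of a uniruled
projective manifold give a conic connection on the family of its varieties of
minimal rational tangents (VMRT). By the extension theorem of Hwang and Mok
\cite{HM01}, the local isomorphism type of this VMRT-structure determines many
Fano manifolds. This makes the local classification of cone structures a
central problem of the theory, see \cite{HwICM}.

In both examples the conic connection is characteristic. For such connections
Hwang and Neusser \cite{HN} introduced the cubic torsion, which vanishes for
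VMRT-structures but detects the Weyl curvature of a conformal structure. \v Cap
and Neusser \cite{CN} recently interpreted this invariant geometrically and
computed it for isotrivial structures with homogeneous fibers. Their article
motivates the two questions that we study here: for which cone structures can
the cubic torsion be non-zero, and what do the structures look like for which
it vanishes?

The known classification results mostly concern isotrivial structures, for
which the theory of $G$-structures is available. Homogeneous fibers are treated
in \cite{HN,HL,CN,Liu}. Hwang \cite{Hw10,Hw13} proved local flatness of
VMRT-structures whose fibers are smooth hypersurfaces of degree at least three
and dimension at least two. Fu and Hwang \cite{FH} proved it for many complete
intersections under the assumption of isotriviality. This assumption excludes
the most familiar examples, such as the lines on a cubic hypersurface, whose
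VMRT is a complete intersection that changes from point to point.

We answer both questions for cone structures whose fibers are smooth complete
intersections of dimension $p\geq2$ and multidegree $(d_1,\dots,d_c)$. We assume
neither isotriviality nor the existence of any compact curves. The starting
point, in Section \ref{s2}, is to replace principal connections by torsion-free
linear connections which need not preserve the cone structure. In Section
\ref{s3} we combine this with Saito's division lemma \cite{Sa} to prove Theorem
\ref{thm_vanish}: if some $d_a\geq3$, then the cubic torsion of a characteristic
conic connection vanishes.

Section \ref{s4} treats vanishing cubic torsion, for all multidegrees. Theorem
\ref{thm_model} says that the structure is then locally given by the lines on a
variety
$$
x_0y_a=G_a(x_1,\dots,x_n,y_1,\dots,y_c),\qquad a=1,\dots,c,
$$
in the weighted projective space $\P(1^{n+1},d_1-1,\dots,d_c-1)$, where $G_a$ has
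weighted degree $d_a$. So these structures are algebraic and depend on
finitely many parameters.

Intersections of quadrics behave differently, as we show in Section \ref{s5}.
For arbitrary functions $\la_i(x^i)$ of one variable with distinct values, the
equations
$$
\sum_i\la_i^k\prod_{j\neq i}(\la_i-\la_j)\,(dx^i)^2=0,\qquad k=0,\dots,c-1,
$$
define a cone structure with a characteristic conic connection, whose cubic
torsion can be non-zero. For $k=0$, the left hand side is Levi-Civita's normal
form \cite{LC} for a metric that shares its geodesics with another one. Our main
result, Theorem \ref{thm_main}, states that there is nothing else: a cone
structure of complete intersection type with a characteristic conic connection
is conformal, is of Levi-Civita type, or comes from lines on a weighted complete
intersection. One case is left open, namely non-zero cubic torsion for special
intersections of $c\geq3$ quadrics with $p<2c$. In particular, the
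classification is complete in the range $p>2c$, in which Hartshorne's conjecture
\cite{Ha} predicts that all smooth projective varieties are complete
intersections.

Section \ref{s6} contains a global application. Theorem \ref{thm_Fano} shows
that a Fano manifold of Picard number one whose VMRT-structure is of complete
intersection type is one of the weighted complete intersections above. For
hypersurfaces one obtains the quadric, which is due to Hwang \cite{Hw13}. Locally
flat structures were treated under additional hypotheses by Li \cite{Li}.

\section{Conic connections induced by linear connections}\label{s2}
We first fix notation and then express the basic invariants in terms of a linear
connection. All objects are holomorphic, and $M$ is a connected manifold of
dimension $n$.

\subsection{Cone structures and their invariants}
A \emph{cone structure} is a closed submanifold $\C\subset\P TM$ for which the
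projection $\pi:\C\to M$ is a surjective submersion. We write $\wh\C\subset TM$
for the set of non-zero vectors whose direction lies in $\C$. For
$v\in\wh\C_x$, let $E_v\subset T_xM$ be the tangent space of $\wh\C_x$ at $v$ and
put $T_v:=E_v/\CC v$. The preimages of $0\subset\CC v\subset E_v$ under $T\pi$
form subbundles $\mathcal V\C\subset T^{-1}\C\subset T^{-2}\C$ of $T\C$. A
\emph{conic connection} is a line subbundle $\F$ with
$T^{-1}\C=\mathcal V\C\oplus\F$. It is \emph{characteristic} if Lie brackets with
sections of $\F$ preserve $T^{-2}\C$.

For characteristic $\F$ we use the description of the cubic torsion from
Sections 2.3 and 2.6 of \cite{CN}. Let $\xi$ be a local nowhere vanishing section
of $\F$. For a vertical field $\eta$, there is a unique vertical field $\eta'$
with $[\xi,[\xi,\eta]]\equiv2[\xi,\eta']$ modulo $T^{-1}\C$. The fields
$\eta^+:=[\xi,\eta]-\eta'$ span a complement to $\mathcal V\C\oplus\F$ in
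$T^{-2}\C$. Sending $\eta$ to the vertical component of $-[\xi,\eta^+]$ defines an
endomorphism of $\mathcal V\C$, whose trace-free part is the \emph{cubic torsion}
$\chi_\F$, evaluated on $\xi$.

The second fundamental form $\II_v:T_v\times T_v\to T_xM/E_v$ of the fiber is
given by $\II_v(w,u)=\partial_wu\bmod E_v$ for vector fields $w,u$ on $\wh\C_x$. A
\emph{symmetrizer} at $v$ is an endomorphism $A$ of $T_v$ such that
$\II_v(Aw,u)=\II_v(w,Au)$ for all $w,u$.

\subsection{The role of curvature}
Let $\nabla$ be a torsion-free connection on $TM$ with curvature $R$. For
$v,w\in T_xM$ we denote by $w^h$ and $w^\up$ the horizontal and the vertical lift
of $w$ to $v\in TM$. If the geodesic spray $S:=v^h$ is tangent to $\wh\C$, then
the geodesics with directions in $\C$ form a conic connection, which we call
\emph{induced by} $\nabla$.

\begin{prop}\label{prop_basic}
The connection $\nabla$ induces a characteristic conic connection $\F$ on $\C$
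if and only if
\begin{equation}\label{char}
w^h\in T_v\wh\C\quad\text{for all } v\in\wh\C\text{ and }w\in E_v.
\end{equation}
In this case, the following holds for all $v\in\wh\C$.
\begin{enumerate}
\item $R(w,u)v\in E_v$ for all $w,u\in E_v$.
\item The cubic torsion is the trace-free part of the endomorphism $J_v$ of $T_v$
induced by $w\mapsto R(w,v)v$.
\item $J_v$ is a symmetrizer.
\end{enumerate}
\end{prop}
\begin{proof}
For sections $w,u$ of the pullback of $TM$ to its total space, one has
\begin{equation}\label{br1}
\begin{aligned}
{}[w^h,u^h]&=(\nabla_{w^h}u-\nabla_{u^h}w)^h-(R(w,u)v)^\up,\\
[w^h,u^\up]&=(\nabla_{w^h}u)^\up-(\nabla_{u^\up}w)^h.
\end{aligned}
\end{equation}
Writing $\dot u=\nabla_Su$, we get in particular
\begin{equation}\label{br2}
[S,u^\up]=\dot u^\up-u^h,\qquad [S,u^h]=\dot u^h+(R(u,v)v)^\up .
\end{equation}
Both conditions in the statement imply that $S$ is tangent to $\wh\C$, so we
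assume this. From now on, $w,u$ are sections of $E$ over $\wh\C$. The preimage of
$T^{-2}\C$ in $T\wh\C$ is spanned by the fields $u^\up$ and $[S,u^\up]$, and
$[S,[S,u^\up]]$ projects to $-2\dot u\in TM$. So $\F$ is characteristic if and
only if $\dot u\in E$ for all $u$. Since $[S,u^\up]$ is tangent to $\wh\C$, this
is equivalent to \eqref{char}.

(1) The field $\nabla_{w^\up}u-\nabla_{u^\up}w$ is the bracket of $w$ and $u$
along the fibers, so it lies in $E$. Tangency of $[w^h,u^\up]-[u^h,w^\up]$ now
gives $\nabla_{w^h}u-\nabla_{u^h}w\in E$, and then tangency of $[w^h,u^h]$ gives
the claim.

(2) A local hypersurface in $\wh\C$ tangent to $S$ and transversal to $v^\up$ is
identified with an open subset of $\C$, on which we take $\xi=S$. We may compute
modulo the span of $S$ and $v^\up$, which is preserved by $[S,\cdot\,]$. For
$\eta=u^\up$, \eqref{br2} gives $\eta'=\dot u^\up$, $\eta^+=-u^h$ and
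$-[\xi,\eta^+]=\dot u^h+(R(u,v)v)^\up$.

(3) Differentiating along the fiber and using (1), we get
$\II_v(w,J_vu)=R(u,v)w\bmod E_v$. By the Bianchi identity,
$R(u,v)w-R(w,v)u=R(u,w)v$, which lies in $E_v$.
\end{proof}

\section{Cone structures of complete intersection type}\label{s3}
In this section we show that the results of Section \ref{s2} apply whenever the
fibers are complete intersections, and we derive the basic restriction on the
curvature.

\subsection{Complete intersections}
Let $W$ be a vector space of dimension $n$. By a \emph{complete intersection} we
always mean a subvariety $Z\subset\P W$ of dimension $p=n-1-c\geq2$ defined by
$c\geq1$ forms $f_1,\dots,f_c$ of degrees $d_a\geq2$, whose differentials are
linearly independent at each point of the cone $\wh Z\subset W\setminus\{0\}$.
Recall that $Z$ is connected, that its ideal $I$ is generated by the $f_a$, that
all sections of $\cO_Z(k)$ are restrictions of polynomials, and that
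$H^1(Z,\cO(k))=0$ for all $k$.

We denote by $q_1,\dots,q_s$ the symmetric bilinear forms corresponding to those
$f_a$ which have degree two. For $v\in\wh Z$ we put
$$
K_v:=\{w\in W: q_1(v,w)=\dots=q_s(v,w)=0\}\supset E_v .
$$

\begin{lem}\label{lem_Saito}
Let $\phi$ be a polynomial $k$-form on $W$ with $k\leq p$, such that $\phi_v$
restricts to zero on $E_v$ for all $v\in\wh Z$. Then
$\phi=\sum_a(f_a\alpha_a+df_a\wedge\beta_a)$ for polynomial forms
$\alpha_a,\beta_a$. In particular, $\phi=0$ if $\phi$ has constant coefficients.
If $\phi$ is a $2$-form with linear coefficients, then
$\phi_v=\sum_a\beta_a\wedge q_a(\cdot,v)$ for unique $\beta_a\in W^*$.
\end{lem}
\begin{proof}
Saito's theorem \cite{Sa} concerns elements $\omega_1,\dots,\omega_c$ of a free
module over a Noetherian ring. It says that a $k$-form $\phi$ with
$\phi\wedge\omega_1\wedge\dots\wedge\omega_c=0$ lies in the exterior ideal
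generated by the $\omega_a$, provided that $k$ is less than the depth of the
ideal of coefficients of $\omega_1\wedge\dots\wedge\omega_c$. We apply this to
the $df_a$ over the Cohen--Macaulay ring $\CC[W]/I$. The coefficients vanish
simultaneously only at the vertex, so the depth is $p+1$. The special cases
follow by comparing degrees. Finally, $\sum\beta_a\wedge q_a(\cdot,v)=0$ implies
$\beta_a(v)=0$ for $v\in\wh Z$, and $\wh Z$ spans $W$.
\end{proof}

\begin{defin}
A cone structure is of \emph{complete intersection type} if its fibers are
complete intersections of a fixed multidegree $(d_1,\dots,d_c)$.
\end{defin}

Since $H^1(\P W,\mathcal I_Z(k))=0$, the theorem on cohomology and base change
shows that the equations of one fiber extend to equations $f_a(x,v)$ for the
nearby fibers which are holomorphic in $x$.

\begin{lem}\label{lem_conn}
Any conic connection on a cone structure of complete intersection type is
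locally induced by a torsion-free connection.
\end{lem}
\begin{proof}
In local coordinates, the difference between $\F$ and the family of straight
lines is a section over $\C$ of $(\pi^*TM/\cO(-1))\otimes\cO(2)$. On each fiber,
$H^1(\cO(1))=0$ and all sections of $\cO(2)$ are quadratic forms. So by base
change this section locally lifts to a section of $S^2T^*M\otimes TM$, which up
to sign provides the required Christoffel symbols.
\end{proof}

\subsection{Vanishing of the cubic torsion}
The idea is to convert the curvature into differential forms that vanish on the
fiber. Their degree is so low that they only see the quadrics among its
equations.

\begin{thm}\label{thm_vanish}
Let $\F$ be a characteristic conic connection on a cone structure of complete
intersection type, and suppose that $d_a\geq3$ for some $a$. Then $\chi_\F=0$.
More precisely, the curvature of any torsion-free connection inducing $\F$ has
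the following property:
\begin{equation}\label{star}
\text{for all }v\in\wh\C,\text{ the map }w\mapsto R(w,v)v\text{ induces a scalar
on }K_v/\CC v.
\end{equation}
\end{thm}
\begin{proof}
We work in one tangent space $W$ with fiber $Z$. For $\omega\in\Lambda^pW^*$,
define a $(p+1)$-form $R\omega$ on $W$ with linear coefficients by
$$
(R\omega)_v(w_0,\dots,w_p)=\sum_{i<j}(-1)^{i+j}
\omega(R(w_i,w_j)v,w_0,\dots,\wh{w_i},\dots,\wh{w_j},\dots,w_p).
$$
By Proposition \ref{prop_basic} (1), its restriction to $E_v$ depends only on the
restriction of $\omega$. As $\dim E_v=p+1$, there is a unique $\tau_v\in E_v^*$
such that $(R\omega)_v=\tau_v\wedge\omega$ on $E_v$ for all $\omega$. This defines
a section $\tau$ of $E^*(1)$ over $Z$. The kernel of
$W^*\otimes\cO(1)\to E^*(1)$ is $\bigoplus\cO(2-d_a)$, which has no first
cohomology. So $\tau$ extends to a $1$-form on $W$ with linear coefficients.

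Put $\phi:=R\omega-\tau\wedge\omega$, and let $\iota$ denote insertion of the
Euler field. Then $\iota\phi$ is a $p$-form with quadratic coefficients which
vanishes on all $E_v$. By Lemma \ref{lem_Saito},
$$
\iota\phi=\sum_{d_a=2}(f_a\alpha_a+df_a\wedge\beta_a)
+\sum_{d_a=3}df_a\wedge\beta_a ,
$$
where the $\alpha_a$, and the $\beta_a$ in the second sum, are constant. The
second sum is therefore closed, and Cartan's formula gives
$$
(p+2)\phi=\iota\,d\phi+\sum_{d_a=2}df_a\wedge(\alpha_a-d\beta_a).
$$
Hence $\phi_v$ vanishes on every subspace $\Pi$ of dimension $p+1$ with
$v\in\Pi\subset K_v$.

Let $w_0=v,w_1=w,w_2,\dots,w_p$ be a basis of such a subspace. Take
$\omega=\zeta\wedge\ep^2\wedge\dots\wedge\ep^p$, where $\zeta$ annihilates $\Pi$
and $\ep^i(w_j)=\delta^i_j$. Then $0=\phi_v(w_0,\dots,w_p)=\zeta(R(w,v)v)$, so
$R(w,v)v\in\Pi$. By assumption $\dim K_v>p+1$, so the subspaces $\Pi$ containing
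a given $w\in K_v$ intersect in the span of $v$ and $w$. Thus every vector of
$K_v/\CC v$ is an eigenvector, which proves \eqref{star}. Proposition
\ref{prop_basic} (2) then gives $\chi_\F=0$.
\end{proof}

If all $d_a=2$, then $K_v=E_v$. So for every multidegree, $\chi_\F=0$ is
equivalent to \eqref{star}.

\section{Conic connections with vanishing cubic torsion}\label{s4}
We first find coordinates in which the curves of $\F$ are straight lines. Then we
construct the models and show that they realize all possible Taylor expansions
in such coordinates.

\subsection{Straightening the curves}
For a bilinear form $P$ and an endomorphism $A$, put
$(P\wedge A)(w,u)v:=P(u,v)Aw-P(w,v)Au$ and
$$
R_P:=P\wedge\Id+\sigma\otimes\Id,\qquad\text{where }\sigma(w,u)=P(u,w)-P(w,u).
$$
The tensors $q_a\wedge A$ and $R_P$ satisfy the Bianchi identity, and
\begin{equation}\label{RP}
R_P(w,v)v=P(v,v)w+(P(v,w)-2P(w,v))v .
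\end{equation}

\begin{lem}\label{lem_Gauss}
If \eqref{star} holds, then locally $R=R_P+\sum_{a=1}^sq_a\wedge A_a$ for
holomorphic tensor fields $P$ and $A_a$.
\end{lem}
\begin{proof}
Fix a point of $M$. The scalar in \eqref{star} is a section of $\cO_Z(2)$, so it
equals $P_1(v,v)$ for a symmetric form $P_1$. On $\wh Z$ we can then write
$$
R(w,v)v-P_1(v,v)w\equiv-\textstyle\sum_aq_a(w,v)m_a(v)\mod v
$$
for all $w\in W$, with sections $m_a$ of $T\P W|_Z$. Since $H^1(Z,\cO)=0$, these
are induced by endomorphisms $A_a$ of $W$. For
$R':=R-R_{P_1}-\sum q_a\wedge A_a$, the vector $R'(w,v)v$ is a multiple of $v$ on
$\wh Z$. Hence
$$
R'(w,v)v=\beta(w,v)v+\textstyle\sum_aq_a(v,v)A'_aw
$$
on all of $W$, for a bilinear form $\beta$ and endomorphisms $A'_a$. Setting $w=v$
shows that $\beta(v,v)=\sum b_aq_a(v,v)$ for constants $b_a$. It also shows that
$A'_a=-b_a\Id$, because a regular sequence of quadrics has no linear syzygies.
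Thus $R'(w,v)v=\beta(w,v)v-\beta(v,v)w$. Choose $P_2$ with
$P_2(v,w)-2P_2(w,v)=\beta(w,v)$. A tensor satisfying the Bianchi identity is
determined by the values $R'(w,v)v$, so \eqref{RP} gives $R'=R_{P_2}$.

It remains to see that $(P,A_a)\mapsto R_P+\sum q_a\wedge A_a$ has constant rank.
For an element of the kernel, \eqref{RP} gives $P(v,v)=0$ and then
$A_av\in\CC v$ for all $v\in\wh Z$. So the $A_a$ are scalars, and arbitrary
scalars determine a unique $P$. The kernel thus has dimension $s$.
\end{proof}

The identity in Lemma \ref{lem_Gauss} is the Gauss equation for an immersion into
$\P^{n+s}$ with second fundamental forms $q_a$. We show that the remaining
integrability conditions follow from it. This idea is classical for Riemannian
submanifolds \cite{Al}.

\begin{prop}\label{prop_lines}
Let $\F$ be a characteristic conic connection with $\chi_\F=0$ on a cone structure
of complete intersection type. Then around each point of $M$ there are
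coordinates in which all curves of $\F$ are straight lines.
\end{prop}
\begin{proof}
Choose $\nabla$ as in Lemma \ref{lem_conn} and $P,A_a$ as in Lemma
\ref{lem_Gauss}. By \eqref{char}, the $1$-form $w\mapsto(\nabla_wq_a)(v,v)$ on
$T_xM$ pulls back to zero on $\wh\C_x$, and hence so does its exterior
derivative. By Lemma \ref{lem_Saito} there are $1$-forms $\alpha_{ab}$ on $M$ with
\begin{equation}\label{Codazzi}
(\nabla_wq_a)(u,v)-(\nabla_uq_a)(w,v)
=-\textstyle\sum_b(\alpha_{ab}\wedge q_b(\cdot,v))(w,u).
\end{equation}
Let $e_j$ be a local frame with dual coframe $\theta^i$ and connection forms
$\gamma^i_j$. Put $P_j=P(\cdot,e_j)$, $q_{aj}=q_a(\cdot,e_j)$ and
$A^i_a=\theta^i\circ A_a$. Consider the square matrices of size $1+n+s$ given by
$$
\Omega=\begin{pmatrix}0&-P_j&\beta_b\\ \theta^i&\gamma^i_j&-A^i_b\\
0&q_{aj}&\alpha_{ab}\end{pmatrix},\qquad
\Theta=d\Omega+\Omega\wedge\Omega-\sigma\Id,
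$$
where $\beta_b=0$ for the moment. We sum over repeated indices. The first column
of $\Theta$ vanishes, since $\sigma=-P_j\wedge\theta^j$, $\nabla$ is torsion-free
and $q_a$ is symmetric. Moreover, $\Theta^i_j=0$ by Lemma \ref{lem_Gauss} and
$\Theta^a_j=0$ by \eqref{Codazzi}. Writing $C_j=\Theta^0_j$, the Bianchi identity
$d\Theta+\Omega\wedge\Theta-\Theta\wedge\Omega=-d\sigma\Id$ gives
\begin{equation}\label{Bianchi}
d\sigma=C_j\wedge\theta^j,\qquad
\theta^i\wedge C_j+\delta^i_j\,d\sigma=\Theta^i_a\wedge q_{aj}.
\end{equation}
Let $v\in\wh\C$ and $C_v=v^jC_j$. By the second equation,
$\zeta\wedge C_v+\zeta(v)d\sigma$ vanishes on $E_v$ for each covector $\zeta$.
Inserting $v$, we obtain
$$
\zeta(v)(C_v+\iota_vd\sigma)=\zeta\wedge\iota_vC_v\quad\text{on }E_v.
$$
Since $p\geq2$, the covectors with $\zeta(v)=0$ show that $\iota_vC_v$ vanishes on
$E_v$, and hence so does $C_v+\iota_vd\sigma$. By Lemma \ref{lem_Saito},
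$C_j+\iota_{e_j}d\sigma=\beta'_a\wedge q_{aj}$ for some $1$-forms $\beta'_a$.
Wedging with $\theta^j$ and using the first equation in \eqref{Bianchi} yields
$4\,d\sigma=0$.

Now put $\beta_b=-\beta'_b$. This makes $C_j$ vanish and otherwise affects only
the last $s$ columns of $\Theta$. For each row index $*$, the Bianchi identity now
gives $\Theta^*_a\wedge q_a(\cdot,v)=0$. For $v\in\wh\C$ the covectors
$q_a(\cdot,v)$ are independent and vanish on $E_v$, so each $\Theta^*_a$ vanishes
on $E_v$. By Lemma \ref{lem_Saito}, $\Theta=0$.

Writing $\sigma=d\rho$, we can thus solve $d\Phi=\Phi(\Omega-\rho\Id)$ with
$\Phi=\Id$ at the given point. Along a geodesic with velocity $v\in\wh\C$ we have
$q_a(v,v)=0$, so the columns of $\Phi$ satisfy
$$
\dot\Phi_0=v^j\Phi_j-\rho(v)\Phi_0,\qquad
(v^j\Phi_j)^{\textstyle\cdot}=-P(v,v)\Phi_0-\rho(v)v^j\Phi_j .
$$
Hence $\Phi_0$ stays in a fixed two-dimensional subspace. Its first $n+1$
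components define a local biholomorphism to $\P^n$ which maps the curves of $\F$
into lines.
\end{proof}

\subsection{Lines on weighted complete intersections}\label{sec_model}
Give the variables $x_0,x_1,\dots,x_n$ weight $1$ and the variable $y_a$ weight
$d_a-1$, and write $x=(x_1,\dots,x_n)\in W$. Let $G=(G_1,\dots,G_c)$, where
$G_a(x,y)$ is weighted homogeneous of degree $d_a$, and suppose that the forms
$f_a:=G_a(\cdot,0)$ define a complete intersection $Z$. Put
$$
X_G:=\{x_0y_a=G_a(x,y),\ a=1,\dots,c\}\subset\P(1^{n+1},d_1-1,\dots,d_c-1).
$$
The $(a,b)$-entry of $\partial_yG(0,0)$ vanishes unless $d_b=d_a+1$, so this
matrix is nilpotent. Hence $X_G$ is smooth at the origin of the chart $x_0=1$, and
$x$ is a local coordinate system there. By a \emph{line} on $X_G$ we mean a curve
$t\mapsto(x+tv,Y(t))$ in this chart that lies on $X_G$, where each $Y_a$ is a
polynomial of degree at most $d_a-1$. For $v\in\wh Z$, the curve $(tv,0)$ is a
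line, and we next describe the lines close to these.

Let $\eta_a$ be the coefficient of $t^{d_a-1}$ in $Y_a$. The polynomial
$G_a(x+tv,Y(t))$ has degree at most $d_a$, with top coefficient $G_a(v,\eta)$. So
the curve is a line if and only if $G(v,\eta)=0$ and
\begin{equation}\label{eqY}
Y_a(t)=G_a(x+tv,Y(t))-t^{d_a}G_a(v,\eta),\qquad a=1,\dots,c.
\end{equation}
For $x=0$ and any $v\in W$, this equation has the solution $Y=0$. There, the
derivative of the right hand side with respect to $Y$ is nilpotent. Indeed, it
sends the monomial $t^{d_b-j}$ in component $b$ to zero if $j=1$, and otherwise
to a tuple of multiples of the $t^{d_a-j+1}$. So for small $x$ and $|v|\leq1$ there
is a unique small solution $Y$, which is holomorphic in $(x,v)$. By uniqueness,
replacing $v$ by $\la v$ replaces $Y(t)$ by $Y(\la t)$. Thus $\eta_a(x,v)$ is a form
of degree $d_a-1$ in $v$, and
$$
f^G_a(x,v):=G_a(v,\eta(x,v))
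$$
is a form of degree $d_a$ in $v$ with $f^G_a(0,\cdot)=f_a$.

\begin{defin}
We denote by $\C^G$ the cone structure on a neighborhood of $0\in W$ defined by
the equations $f^G_a(x,v)=0$.
\end{defin}

\begin{prop}\label{prop_model}
\begin{enumerate}
\item The flat connection of $W$ induces a characteristic conic connection on
$\C^G$, whose cubic torsion vanishes.
\item Let $H$ have the same weighted degrees as $G$ and be homogeneous of degree
$k\geq1$ in $y$. Then
$$f^{G+H}(x,v)=f^G(x,v)+H(v,df(v)x)+O(|x|^{k+1}).$$
\end{enumerate}
\end{prop}
\begin{proof}
(1) Condition \eqref{char} says that $\partial_xf^G(x,v)w=0$ for
$v\in\wh\C^G_x$ and $w\in E_v$. Moving $v$ inside $\wh\C^G_x$ in the direction $w$
gives a variation $\delta Y$ such that, along the line,
$$
\delta Y=t\,\partial_xG\cdot w+\partial_yG\cdot\delta Y .
$$
Since $\Id-\partial_yG$ is invertible at $t=0$, we get $\delta Y(0)=0$. Thus
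$\delta Y/t$ is a tuple of polynomials of degrees at most $d_a-2$. Dividing the
displayed equation by $t$ shows that it solves the linearization of \eqref{eqY}
for the variation of $x$ in the direction $w$. This linearization has a unique
solution, so $\partial_x\eta\cdot w=0$ and \eqref{char} follows. The cubic torsion
vanishes by Proposition \ref{prop_basic} (2).

(2) Fix $(x,v)$ and consider \eqref{eqY} for $G^\ep(x,y):=G(x,\ep y)$. For $\ep=0$
its solution is $Y_a=f_a(x+tv)-t^{d_a}f_a(v)$, with $\eta^0=df(v)x$. For small
$\ep$, the implicit function theorem gives solutions $Y^\ep$ with top coefficients
$\eta^\ep$. By weighted homogeneity, $\ep^{d_a}Y^\ep_a(t/\ep)$ is the small
solution of \eqref{eqY} for $G$ at $(\ep x,v)$. Hence
$f^G(\ep x,v)=G(v,\ep\eta^\ep)$. Passing to $G+H$ changes $G^\ep$, and thus
$\eta^\ep$, by $O(\ep^k)$. So it changes $f^G(\ep x,v)$ by
$\ep^kH(v,\eta^0)+O(\ep^{k+1})$.
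\end{proof}

\subsection{The local normal form}

\begin{thm}\label{thm_model}
A cone structure $\C$ of complete intersection type admits a characteristic conic
connection with vanishing cubic torsion near a point $o\in M$ if and only if its
germ at $o$ is isomorphic to the germ of some $\C^G$ at $0$. The curves of the
conic connection then correspond to lines on $X_G$.
\end{thm}
\begin{proof}
One implication is Proposition \ref{prop_model} (1). For the other, Proposition
\ref{prop_lines} lets us assume that $o=0\in W$ and that the conic connection is
induced by the flat connection. Let $\tilde f(x,v)$ be equations for $\C$ and put
$f=\tilde f(0,\cdot)$. Starting from $G=f$, we modify $G$ and $\tilde f$
inductively. Suppose that
$$
\tilde f(x,v)-f^G(x,v)=\nu(x,v)+O(|x|^{k+1}),
$$
where $\nu$ is homogeneous of degree $k\geq1$ in $x$. Fix $x\in W$, $v_0\in\wh Z$
and $w_0\in E_{v_0}$. By the implicit function theorem, $(v_0,w_0)$ extends to a
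curve $(v(\ep),w(\ep))$ of tangent vectors to $\wh\C_{\ep x}$, and to such a curve
for $\wh\C^G_{\ep x}$, in such a way that the two curves agree modulo $\ep^k$.
Subtracting the conditions \eqref{char} for the two structures, the coefficient
of $\ep^{k-1}$ gives
$$\partial_x\nu(x,v_0)w_0=0.$$
So for $v\in\wh Z$ the polynomial $\nu(\cdot,v)$ descends to $W/E_v$, which is
identified with $\CC^c$ by $df(v)$. This means that
$$
\nu_a(x,v)=\textstyle\sum_{|\beta|=k}g_{a\beta}(v)\,(df(v)x)^\beta
$$
for holomorphic functions $g_{a\beta}$ on $\wh Z$, homogeneous of degree
$d_a-\sum_b\beta_b(d_b-1)$. These are restrictions of polynomials, and they are
zero if the degree is negative. Put $H_a(x,y)=\sum g_{a\beta}(x)y^\beta$. Then
$$
\nu_a(x,v)=H_a(v,df(v)x)+\textstyle\sum_bB_{ab}(x,v)f_b(v)
$$
for polynomials $B_{ab}$ of bidegree $(k,d_a-d_b)$. We replace $G$ by $G+H$ and
$\tilde f_a$ by $\tilde f_a-\sum B_{ab}\tilde f_b$. The new $\tilde f$ still defines
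$\C$ near $0$, and $\tilde f-f^G=O(|x|^{k+1})$ by Proposition \ref{prop_model} (2).

For $k>\max d_a$ we have $H=0$, so $G$ does not change any more. For this final
$G$, the restriction of $f^G$ to $\wh\C$ vanishes to infinite order along $\wh Z$.
Hence $\C\subset\C^G$ near $0$. As the fibers are connected manifolds of the same
dimension, equality holds.
\end{proof}

\begin{rem}
For $c=1$ and $d_1\geq3$, the only possibility is $G=f(x)+\ell(x)y$ with $\ell$
linear, and $\ell$ can be absorbed into $x_0$. So Theorems \ref{thm_vanish} and
\ref{thm_model} recover local flatness for hypersurfaces \cite{Hw13}. For
multidegree $(2,3)$, the variable $y_2$ can be eliminated if it occurs in $G_1$,
and $X_G$ is then a cubic hypersurface.
\end{rem}

\section{Intersections of quadrics}\label{s5}
It remains to study non-zero cubic torsion when all $d_a=2$. For $c=1$ we have a
conformal structure, whose null geodesics form a characteristic conic connection.
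So we assume $c\geq2$.

\subsection{Cone structures of Levi-Civita type}
Put $b(t):=(1,t,\dots,t^{c-1})\in\CC^c$.

\begin{defin}
An intersection of quadrics is of \emph{Vandermonde type} if in some basis it is
given by $\sum_i b(\la_i)(v^i)^2=0$ for distinct numbers $\la_1,\dots,\la_n$. A cone
structure is of \emph{Levi-Civita type} if around each point there are coordinates
in which it is given by
\begin{equation}\label{LC}
\sum_{i}b(\la_i)\,\Pi_i\,(dx^i)^2=0,\qquad\Pi_i:=\prod_{j\neq i}(\la_i-\la_j),
\end{equation}
for functions $\la_i=\la_i(x^i)$ with pairwise distinct values.
\end{defin}

Varieties of Vandermonde type are smooth, since any $c$ of the $b(\la_i)$ are
independent. It is classical that every smooth intersection of two quadrics is of
this type.

\begin{thm}\label{thm_LC}
A cone structure whose fibers are of Vandermonde type and of dimension $p\geq2$
locally admits a characteristic conic connection if and only if it is of
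Levi-Civita type. In this case, such a connection is induced by the Levi-Civita
connection of $g=\sum\Pi_i(dx^i)^2$.
\end{thm}
\begin{proof}
Collect the equations into a $\CC^c$-valued symmetric form $q$. By Lemma
\ref{lem_Saito}, condition \eqref{char} is equivalent to
\begin{equation}\label{mu}
(\nabla_wq)(v,v)=\mu(v)q(v,w)+\alpha(w)q(v,v)
\end{equation}
for matrix valued $1$-forms $\mu$ and $\alpha$. Restricting to $v\in\wh\C$ shows
that they are unique, and hence holomorphic. The eigenvectors of a pencil of
equations with simple spectrum give a local frame $e_i$ with
$q(e_i,e_j)=\delta_{ij}a_i$. The $[a_i]$ are distinct points of a rational normal
curve in $\P^{c-1}$. Write $\nabla_{e_k}e_j=\sum_i\Gamma^i_{kj}e_i$,
$\mu_i=\mu(e_i)$ and $\alpha_i=\alpha(e_i)$. Then \eqref{mu} says that
$\Gamma^i_{kj}=0$ for distinct $i,j,k$, and that for $i\neq j$
\begin{equation}\label{sys}
\begin{aligned}
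e_i(a_j)-2\Gamma^j_{ij}a_j&=\alpha_ia_j,\\
-2\Gamma^j_{ji}a_j-2\Gamma^i_{jj}a_i&=\mu_ia_j,\\
e_i(a_i)-2\Gamma^i_{ii}a_i&=(\mu_i+\alpha_i)a_i .
\end{aligned}
\end{equation}

For \eqref{LC}, take $e_i=\partial_i$ and $a_i=\Pi_ib(\la_i)$. The Christoffel
symbols of $g$ are $\Gamma^j_{ij}=\partial_i\Pi_j/2\Pi_j$ and, for $i\neq j$,
$\Gamma^i_{jj}=-\partial_i\Pi_j/2\Pi_i$. They satisfy \eqref{sys} with $\alpha=0$ and
$\mu_ib(t)=\la_i'\,(b(t)-b(\la_i))/(t-\la_i)$.

Conversely, a characteristic conic connection gives a solution of \eqref{mu} by
Lemma \ref{lem_conn}. Then $[e_i,e_j]$ lies in the span of $e_i$ and $e_j$, so
after rescaling $e_i=\partial_i$ for some coordinates. By the first equation in
\eqref{sys}, the line $\CC a_j$ is parallel for $d-\alpha$ in all coordinate
directions except the $j$th. So each curvature component of $d-\alpha$ preserves
$n-2\geq c+1$ lines in general position, and thus is scalar. After a change of
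the equations we may therefore assume that $\alpha$ is scalar. Then $[a_j]$ depends
only on $x^j$. The rational normal curve is determined by any $n-1\geq c+2$ of
these points, so it is constant. Hence we may write $a_j=h_jb(\la_j)$ with
$\la_j=\la_j(x^j)$. Modulo $b(\la_i)$, the system \eqref{sys} gives
$$
\mu_ib(\la_j)\equiv(\alpha_i-\partial_i\log h_j)\,b(\la_j),\qquad
\mu_ib(\la_i)\equiv\la_i'\,b'(\la_i).
$$
Fix $i$. For $0\leq k\leq c-2$, let $P_k(t)$ be the value on $\mu_ib(t)$ of the
linear form which sends $b(t)$ to $t^k(t-\la_i)$. Then $\deg P_k\leq c-1$. For
$k<c-2$, the polynomial $P_{k+1}-tP_k$ vanishes at the $n-1>c$ points $\la_j$,
$j\neq i$, and so is zero. Hence $\deg P_0\leq1$. Since $P_0(\la_i)=\la_i'$, there
is a function $\kappa_i$ such that for all $j\neq i$
$$
\alpha_i-\partial_i\log h_j=\frac{P_0(\la_j)}{\la_j-\la_i}
=\kappa_i+\frac{\la_i'}{\la_j-\la_i}=\kappa_i-\partial_i\log\Pi_j .
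$$
So $\partial_i\log(h_j/\Pi_j)=\alpha_i-\kappa_i$ for $j\neq i$. As $n\geq3$, the form
$\sum(\alpha_i-\kappa_i)dx^i$ is closed, say equal to $d\varphi$, and
$e^{-\varphi}h_j/\Pi_j$ depends only on $x^j$. Absorbing this factor into the
coordinate $x^j$ gives \eqref{LC}.
\end{proof}

\begin{exa}\label{exa}
For $j\geq2$ let the $\la_j$ be distinct non-zero constants. After a change of
coordinates, $g=dr^2+\sum_{j\geq2}h_j^2(dx^j)^2$ with $h_j^2=\la_1-\la_j$, and we
choose $\la_1=r^m$ with $m\geq2$. In the evident orthonormal frame, the curvature
operator is diagonal with entries $-h_j''/h_j$ and $-h_j'h_k'/h_jh_k$. So
$r^{2-m}R$ has a limit $R_0$ at $r=0$, and for $v^1=0$ we get
$$
R_0(w,v)v=\tfrac{m(m-1)}2\Big(\sum_{j\geq2}\la_j^{-1}(v^j)^2\Big)w^1e_1 .
$$
As $n-1>c$, the sum is non-zero for some $v\in\wh\C$ with $v^1=0$, and $e_1\in E_v$
for such $v$. The resulting endomorphism of $T_v$ has rank one, so it is not
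scalar. By continuity, $\chi_\F\neq0$. On the other hand, $\C$ agrees with a flat
cone structure up to order $m-1$ along $r=0$. So for every $c\geq2$ and $p\geq2$,
non-zero cubic torsion occurs and no finite jet determines the structure.
\end{exa}

\subsection{Intersections of quadrics with symmetrizers}
By Proposition \ref{prop_basic} (3), non-zero cubic torsion gives non-scalar
symmetrizers. We now show that these single out the varieties of Vandermonde type.

\begin{prop}\label{prop_Vand}
Let $Z\subset\P W$ be a complete intersection of $c\geq3$ quadrics with $p\geq2c$.
If there is a non-scalar symmetrizer at each point, then $Z$ is of Vandermonde
type.
\end{prop}
\begin{proof}
Let $U\subset S^2W^*$ be the span of the equations and $q:W\times W\to U^*$ the
tautological form. For $Q\in U$ and $w\in W$ write $Qw=Q(w,\cdot)\in W^*$. For
subspaces $U'\subset U$ and $F\subset W$, let $U'F$ be the span of the
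corresponding elements $Qw$. Identifying $W/E_v$ with $U^*$ by $q(v,\cdot)$, the
second fundamental form is induced by $-q$. Orthogonal complements in $T:=T_v$
refer to this form. Throughout, $v\in\wh Z$ is general.

\textbf{Claim 1}: \emph{$Qw\neq0$ for all non-zero $Q\in U$ and $w\in E_v$.}

Let $\Sigma_e\subset W$ be the set of those $w\neq0$ for which $q(w,\cdot)$ has
rank $e<c$. Its closure does not meet $\wh Z$, so $w\mapsto q(w,w)$ has finite
fibers on it. This map has rank at most $e$ on $\Sigma_e$, so
$\dim\P\Sigma_e\leq e-1$. Next, the morphism $Z\times\P U\to\P W^*$,
$(v,Q)\mapsto Qv$, is finite, because it pulls $\cO(1)$ back to an ample bundle.
Hence a linear subspace of codimension $e$ is transversal to $Z$ outside a set of
dimension at most $e-1$. Since $e-1\leq p-e$, it meets $Z$ in dimension $p-e$. For
$w\in\Sigma_e$, the condition $w\in E_v$ defines such a linear section. The union
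of all of them has dimension at most $p-1$, which proves the claim.

A linear subspace disjoint from a Segre variety has codimension larger than the
dimension of that variety. So Claim 1 implies Hopf's inequality
\begin{equation}\label{Hopf}
\dim U'F\geq\dim U'+\dim F-1
\end{equation}
for non-zero subspaces $U'\subset U$ and $F\subset E_v$.

\textbf{Claim 2}: \emph{If a subspace $D\subset T$ satisfies
$\dim D+\dim D^\perp\geq p$, then $T=D\oplus D^\perp$.}

The subspace $D\cap D^\perp$ satisfies the same inequality. Suppose that it has
dimension $m\geq1$. Its preimage $F\subset E_v$ then has dimension $m+1$, with
$q(F,F)=0$ and $\dim UF\leq c+m$. As $v$ is general, subspaces with these
properties cover $\wh Z$. By generic smoothness we can choose $F$ so that $E_v$ is
spanned by $F$ and by vectors $\delta(v)$, where $\delta:F\to W$ is linear and
$q(z,\delta z)=0$ for all $z\in F$.

By \eqref{Hopf}, $\dim UF=c+m$. So $q(z,\cdot):(UF)^*\to U^*$ is a
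$c\times(c+m)$ matrix of linear forms in the $m+1$ variables $z$. It has rank $c$
for $z\neq0$, since $Z$ is smooth. Its maximal minors thus have the generic depth
$m+1$, and its Buchsbaum--Rim complex is exact \cite[Theorem A2.10]{Ei}. In
particular, its syzygies are generated in degree $c>1$. Each $\delta$ defines a
linear syzygy, so $q(F,\delta F)=0$. Therefore $UF$ annihilates $E_v$, which gives
the contradiction $\dim UF\leq c$ and proves the claim.

We call the subspaces in Claim 2 \emph{summands}. Note that $T^\perp=0$. If $A$ is a
non-scalar symmetrizer with eigenvalue $\la$, then the image of $A-\la$ is
orthogonal to its kernel, so it is a proper non-zero summand.

Consider an orthogonal decomposition $T=T'\oplus T''$ into non-zero summands that
depends holomorphically on the point of $Z$. Put $m=\dim T'$ and let
$F\subset E_v$ be the preimage of $T'$. Since $UF$ annihilates the preimage of
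$T''$, \eqref{Hopf} gives $\dim UF=c+m$. Let $w$ be a section of $F$ and let
$u,u'$ be lifts of sections of $T''$. Then $\partial_uw\in E_v$ by orthogonality.
Its class in $E_v/F=T''$ is tensorial and defines an endomorphism $\alpha_w$ of
$T''$, with $\alpha_v=\Id$. Differentiating $Q(w,u')=0$ gives
$Q(\alpha_wu,u')=-(Qw)(\partial_uu')$. Hence there is a well defined linear map
\begin{equation}\label{Psi}
\Psi:UF\to T''^*\otimes T''^*,\qquad\Psi(Qw)(u,u')=Q(\alpha_wu,u').
\end{equation}

\textbf{Claim 3}: \emph{There is a summand of dimension one.}

Let $T''$ be a non-zero summand of minimal dimension $e$, so that $e\leq m$. Near
a general point it can be chosen holomorphically. For $0\neq u\in T''$, let $D$
be the image and $F_0\neq0$ the kernel of the map $F\to T''$, $w\mapsto\alpha_wu$.
The map $UF\to T''^*$, $\zeta\mapsto\Psi(\zeta)(u,\cdot)$, vanishes on $UF_0$. By
\eqref{Hopf} its rank is at most $\dim D$. Its image is spanned by the forms
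$Q(z,\cdot)$ with $z\in D$, so $D$ is a summand. As $u\in D$, minimality gives
$D=T''$.

For $0\neq z\in T''$, put $U_z=\{Q\in U:Q(z,T'')=0\}$ and $j=\dim U_z\geq c-e$. By
the previous paragraph and $T^\perp=0$, the map $\Psi_z:UF\to T''^*$,
$\zeta\mapsto\Psi(\zeta)(\cdot,z)$, is surjective. It vanishes on $U_zF$. So if
$j\geq1$, then \eqref{Hopf} gives $j=c-e$. Some non-zero $Q$ is degenerate on
$T''$, so $e<c$, and hence $j=c-e$ for all $z$.

If $e\geq2$, let $z$ vary on a line in $\P T''$. The spaces $U_z$ and $\ker\Psi_z$
form bundles $\mathcal U$ and $\mathcal N$ of ranks $j$ and $j+m$ on this line. Both
have degree $-e$, being kernels of surjections from trivial bundles onto
$T''^*\otimes\cO(1)$. By Claim 1, $(Q,w)\mapsto Qw$ is a nowhere vanishing section
of $\mathcal N\otimes\cO(1,1)$ over the $(j+m)$-dimensional manifold
$\P\mathcal U\times\P F$. But the top Chern number of this bundle is
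$e\binom{j+m}m-e\binom{j+m-1}m>0$. This contradiction proves the claim.

Now let $T'=T_1$ be a summand of dimension one, so that $\dim F=2$ and
$\dim UF=c+1$. By Claim 1 and Kronecker's normal form for matrix pencils, there
is an identification $U=S^{c-1}F$ under which $U\times F\to UF$ becomes the
multiplication $S^{c-1}F\times F\to S^cF$. The hyperplanes of multiples of the
elements of $F$ form a rational normal curve $N\subset\P U^*$.

\textbf{Claim 4}: \emph{The curve $N$ is locally independent of $v$.}

Let $v,w$ be a basis of $F$ and $Q_k=v^{c-1-k}w^k\in U$. Applying \eqref{Psi} to
$Q_{k+1}v=Q_kw$ gives $Q_k=Q_0(\alpha_w^k\,\cdot,\cdot)$ on $T''$. In particular,
$\alpha_w$ is symmetric for $Q_0$. Each of its eigenvectors spans a summand, so by
Claim 2 it is not isotropic for $Q_0$. This excludes multiple eigenvalues. Thus
$T=T_1\oplus\dots\oplus T_p$ is an orthogonal sum of lines. The point
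$n_i\in\P U^*$ spanned by $q(T_i,T_i)$ is $[0:\dots:0:1]$ for $i=1$. For $i\geq2$ it
is $[b(\tau_i)]$, where $\tau_i$ is the eigenvalue on $T_i$. So the $n_i$ are distinct
points of $N$.

If $u$ and $z$ lift sections of $T_j$ and $T_i$ with $i\neq j$, then
$\partial_uz\in E_v$, so $\partial_uq(z,z)$ is a multiple of $q(z,z)$. Thus along the
integral curves of $T_j$ the $p-1\geq c+2$ points $n_i$, $i\neq j$, are constant.
They determine $N$, and the claim follows.

To finish the proof, choose a general $Q_*\in U$. It is non-degenerate by Bertini's
theorem, and it does not vanish at $n_1$. Identify $U$ with the polynomials of degree
at most $c-1$ in a parameter $t$ on $N$, chosen so that $\deg Q_*\leq c-2$. Let
$t_1(v)$ be the parameter of $n_1$. The identification $U=S^{c-1}F$ comes from an
isomorphism of $F$ with the polynomials of degree at most one, which sends $v$ to a
multiple of $t-t_1$. So there is a unique $z\in F$ with
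$$
((t-t_1)Q)z=Qv\quad\text{for all $Q$ of degree at most }c-2,
$$
and $z\notin\CC v$. Define $L\in\operatorname{End}(W)$ by $Q_*L=tQ_*$, so that $L$
is symmetric for $Q_*$. Then $v=(L-t_1)z$, and $z$ lies in the fixed subspace
$$
W_0:=\{u\in W:(tQ)u=Q(Lu)\text{ for all $Q$ of degree at most }c-2\}.
$$
View $z$ as a vector field on $\wh Z$. Along its integral curves we have $\dot v=z$,
and hence $(L-t_1)\dot z=(1+\dot t_1)z$. Differentiating $Q_*(v,z)=0$ gives
$(2+\dot t_1)Q_*(z,z)=0$, so $\dot t_1=-2$. We can thus use $t_1$ as a parameter and
assume that it is not an eigenvalue of $L$. Then
$dz/dt_1=\frac12(L-t_1)^{-1}z$, so the $k$th derivative of $z$ is a non-zero
multiple of $(L-t_1)^{-k}z$. All these vectors lie in $W_0$. Since $L-t_1$ is a
polynomial in its inverse, we get $v\in W_0$.

Therefore $W_0=W$. So $U$ is spanned by the forms $g(L^k\cdot,\cdot)$, $0\leq k<c$,
where $g$ corresponds to the polynomial $1$. The form $g$ is non-degenerate, since
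$Q_*$ is. A multiple eigenvalue of $L$ would give an eigenvector which is isotropic
for $g$, and hence a singular point of $Z$. So $L$ has simple spectrum, and $Z$ is
of Vandermonde type.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm_main}
Let $\C$ be a cone structure of complete intersection type with fibers of dimension
$p\geq2$ and multidegree $(d_1,\dots,d_c)$. If $c\geq3$ and all $d_a=2$, assume that
$p\geq2c$. If $\C$ admits a characteristic conic connection $\F$, then one of the
following holds.
\begin{enumerate}
\item $\chi_\F=0$, and around each point $\C$ is isomorphic to the structure $\C^G$
defined by the lines on some $X_G$.
\item $c=1$, $d_1=2$, and $\C$ is a conformal structure.
\item $c\geq2$, all $d_a=2$, and $\C$ is of Levi-Civita type.
\end{enumerate}
Conversely, all these structures locally admit a characteristic conic connection.
\end{thm}
\begin{proof}
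If $\chi_\F=0$, apply Theorem \ref{thm_model}. Otherwise all $d_a=2$ by Theorem
\ref{thm_vanish}, and we may assume $c\geq2$. Since $\C$ is connected, Proposition
\ref{prop_basic} gives non-scalar symmetrizers on a dense subset of $\C$, and by
semicontinuity they exist at every point. So all fibers are of Vandermonde type:
this is automatic for $c=2$ and follows from Proposition \ref{prop_Vand} for
$c\geq3$. Now apply Theorem \ref{thm_LC}. The converse is classical in case (2),
and follows from Proposition \ref{prop_model} and Theorem \ref{thm_LC} otherwise.
\end{proof}

\begin{rem}
We do not know whether the assumption $p\geq2c$ can be dropped. Without it, (1) still
holds as soon as all symmetrizers at one point of $\C$ are scalar, because this is an
open condition that forces $\chi_\F=0$.
\end{rem}

\section{An application to Fano manifolds}\label{s6}
Let $X$ be a projective manifold with a family $\cK$ of minimal rational curves whose
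VMRT at a general point is a complete intersection of dimension $p\geq2$. We use the
following facts from \cite{HM99,HM04} and Proposition 3.5 of \cite{HN}. Over a dense
Zariski open subset $M\subset X$, the VMRTs form a cone structure, on which the members
of $\cK$ define a characteristic conic connection with vanishing cubic torsion. A
general member $C$ is an immersed $\P^1$ with normal bundle
$N_C=\cO(1)^p\oplus\cO^c$, and the fibers of $\cO(1)^p$ are the spaces $T_v$. Moreover,
$T_C\cK=H^0(N_C)$, and the evaluation map of the universal family is a submersion
along $C$.

By Theorem \ref{thm_model}, this VMRT-structure is locally isomorphic to some $\C^G$.
To globalize this, we use analytic continuation along minimal rational curves, as
introduced in \cite{HM01}.

\begin{thm}\label{thm_Fano}
If in addition $X$ is a Fano manifold of Picard number one, then $X\cong X_G$ for
some $G$ as in Section \ref{sec_model}.
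\end{thm}
\begin{proof}
Put $r=p+2$, so that $K_X^{-1}|_C=\cO(r)$. Along an arc of $C$, a local $r$th root
$\mathcal L$ of $K_X^{-1}$ is identified with $\cO(1)$, uniquely up to a root of unity.
Let $\cR_m$ be the sheaf of those sections of $\mathcal L^m$ whose restrictions to
arcs of general members $C$ extend to global sections of $\cO(m)$. Since the VMRT is
connected, this property is preserved under analytic continuation.

\textbf{Claim 1}: \emph{For $o\in M$ and $G$ as in Theorem \ref{thm_model}, the stalk
of $\bigoplus\cR_m$ at $o$ is isomorphic to $B:=\CC[x_0,x,y]/(x_0y_a-G_a)$.}

Along the closures of the lines $(tv,0)$, $v\in\wh Z$, the variety $X_G$ is smooth,
$\cO(1)$ is invertible, and $K^{-1}=\cO(r)$ by adjunction. Let $C'$ be the closure of
the nearby line that corresponds to a general member $C$. By \eqref{char}, for
$w\in E_v$ both $w$ and $tw$ are infinitesimal deformations of the line within the
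family. So they extend to sections of $\cO(1)^p\subset N_C$. Hence $t$ has degree one
on $C$ and identifies $C$ with $C'$. The maps from $T_C\cK\otimes\cO$ to $N_C$ and to
$N_{C'}$ have the same kernel along an arc, and therefore everywhere. The resulting
injection $N_C\to N_{C'}$ is an isomorphism, since both bundles have degree $p$. So the
local identification of the canonical bundles extends along $C$. We may thus take
$\mathcal L=\cO(1)$, trivialized by $x_0$, and $\cR_m$ consists of the functions $h$
which are polynomials of degree at most $m$ along the lines.

The lowest order term $h_k$ of such a function at $o$ satisfies
$\partial_v^{m+1}h_k=0$ for $v\in\wh Z$. So it vanishes to order $k-m$ along $Z$, and
since $Z$ is a complete intersection, $h_k\in I^{k-m}$. Here $I^j=\CC[W]$ for $j\leq0$.
In particular, $k\leq2m$. On the other hand, the function $y_a$ on $X_G$ has lowest order
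term $f_a$. So the lowest order terms of the monomials in $x,y$ of weight at most $m$
span $\bigoplus_k(I^{k-m})_k$. Hence $B_m$ surjects onto the stalk of $\cR_m$, which has
the dimension of this direct sum. The latter is the part of degree $m$ of the extended
Rees algebra $\CC[x_0,x,y]/(x_0y_a-f_a)$ of $I$. This algebra has the same Hilbert
function as $B$, since both are defined by regular sequences of the same degrees. The
claim follows.

Let $X'$ be the union of $M$ and the general members of $\cK$. This is a Zariski open
set which meets every divisor, since $X$ has Picard number one.

\textbf{Claim 2}: \emph{The sheaves $\cR_m$ are locally constant on $X'$.}

On $M$ this follows from Claim 1, since the dimension of the stalks is constant. Let
$o'\in X'\setminus M$ lie on a general member $C$, and take a nearby point
$o\in C\cap M$. By definition, the pullback of a germ of $\cR_m$ at $o$ to the universal
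family extends to a neighborhood of the fiber corresponding to $C$. By the identity
theorem, it remains constant along the fibers of the evaluation map. Since this map is
a submersion, we obtain a germ of $\cR_m$ at $o'$. Thus the stalk at $o'$ has dimension
at least $\dim B_m$, which proves the claim.

The Fano manifold $X$ is simply connected, and so is $X'$, whose complement has
codimension at least two. Continuing a non-zero germ of $\cR_1$ and taking its $r$th
power, we obtain a section of $K_X^{-1}$ whose divisor is divisible by $r$. So
$\mathcal L$ can be chosen globally, and it is ample. Then $\cR_m$ is constant on $X'$,
and its stalk is $H^0(X,\mathcal L^m)$ by Hartogs' theorem. Claim 1 now gives
$X\cong\operatorname{Proj}B=X_G$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} C. B. Allendoerfer, \emph{Rigidity for spaces of class greater than one},
Amer. J. Math. 61 (1939), 633--644.
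\bibitem{CN} A. \v Cap, K. Neusser, \emph{Geometry of conic connections},
arXiv:2607.03604.
\bibitem{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic
geometry}, Springer, 1995.
\bibitem{FH} B. Fu, J.-M. Hwang, \emph{Isotrivial VMRT-structures of complete
intersection type}, Asian J. Math. 22 (2018), arXiv:1608.00846.
\bibitem{Ha} R. Hartshorne, \emph{Varieties of small codimension in projective space},
Bull. Amer. Math. Soc. 80 (1974), 1017--1032.
\bibitem{Hw10} J.-M. Hwang, \emph{Equivalence problem for minimal rational curves with
isotrivial varieties of minimal rational tangents}, Ann. Sci. \'Ec. Norm. Sup\'er. 43
(2010), 607--620.
\bibitem{Hw13} J.-M. Hwang, \emph{Varieties of minimal rational tangents of codimension
1}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 629--649.
\bibitem{HwICM} J.-M. Hwang, \emph{Mori geometry meets Cartan geometry: varieties of
minimal rational tangents}, Proc. ICM Seoul 2014, arXiv:1501.04720.
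\bibitem{HL} J.-M. Hwang, Q. Li, \emph{Characteristic conic connections and torsion-free
principal connections}, J. Math. Pures Appl. (2024).
\bibitem{HM99} J.-M. Hwang, N. Mok, \emph{Varieties of minimal rational tangents on
uniruled projective manifolds}, in: Several complex variables, MSRI Publ. 37 (1999),
351--389.
\bibitem{HM01} J.-M. Hwang, N. Mok, \emph{Cartan--Fubini type extension of holomorphic
maps for Fano manifolds of Picard number 1}, J. Math. Pures Appl. 80 (2001), 563--575.
\bibitem{HM04} J.-M. Hwang, N. Mok, \emph{Birationality of the tangent map for minimal
rational curves}, Asian J. Math. 8 (2004), 51--63.
\bibitem{HN} J.-M. Hwang, K. Neusser, \emph{Cone structures and parabolic geometries},
Math. Ann. 383 (2022), arXiv:2010.14958.
\bibitem{LC} T. Levi-Civita, \emph{Sulle trasformazioni delle equazioni dinamiche},
Ann. Mat. Pura Appl. 24 (1896), 255--300.
\bibitem{Li} C. Li, \emph{Fano manifolds with complete intersection type VMRT},
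arXiv:2606.14236.
\bibitem{Liu} Y. Liu, \emph{On isotrivial cone structures of highest weight type},
arXiv:2607.29140.
\bibitem{Sa} K. Saito, \emph{On a generalization of de Rham lemma}, Ann. Inst. Fourier
26 (1976), no. 2, 165--170.
\end{thebibliography}

\end{document}
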